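\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\Lip{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Phase ordering in the dynamical Widom--Rowlinson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the birth-and-death dynamics of the soft-core Widom--Rowlinson model in $\R^d$, $d\ge2$, with an interaction of large but fixed range. Above the bifurcation point of the kinetic equations, a Poisson state in which one type of particles is slightly in excess converges, as $t\to\infty$, to the pure Gibbs phase of that type. The convergence is stretched exponential. For such initial states the mesoscopic limit holds uniformly in $t\in[0,\infty)$. The main tool is a relaxation bound in a pure phase, which is derived from the rotation invariance of the continuum.
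\end{abstract}

\section{Introduction}

How a system with two pure phases chooses between them, when it is released from a disordered state, is a basic question of non-equilibrium statistical physics. In the continuum the natural test case is the model of Widom and Rowlinson \cite{WR}, where particles of opposite types repel and particles of equal types do not interact. Its equilibrium theory is classical. Ruelle \cite{Rue} proved that two phases coexist at large activity. Soft-core potentials were treated by Lebowitz and Lieb \cite{LL} and by Georgii and H\"aggstr\"om \cite{GH}. See \cite{CCK,DH} for geometric methods, and \cite{LMP,DMPV,Pre} for continuous systems with Kac potentials.

Much less is known about the dynamics. Finkelshtein, Kondratiev, Kutoviy and Oliveira \cite{FKKO} constructed the Glauber-type evolution of the soft-core model on a bounded time interval. They showed that under the Lebowitz--Penrose scaling it converges to a pair of kinetic equations. In the space-homogeneous case these equations bifurcate when a parameter $a$ crosses $e$: for $a>e$ they have two stable equilibria and a symmetric saddle. The authors expected this to reflect a dynamical phase transition of the particle system itself. A scaling limit on bounded time intervals cannot decide the matter. At a fixed interaction range the infinite system contains droplets of the wrong phase of every size, and one has to show that they never take over.

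This is the phase ordering problem, a version of which was posed for the stochastic Ising model by Liggett \cite[Chapter~IV, Problem~7]{Lig}. For strongly biased product measures it was solved at zero temperature by Fontes, Schonmann and Sidoravicius \cite{FSS}, on trees by Caputo and Martinelli \cite{CM}, and on $\Z^2$ at all low temperatures by Gheissari and Sly \cite{GS}. The last work covers $d\ge3$ conditionally on a quasi-polynomial bound for the mixing time with plus boundary conditions. For $d=2$ this time is now known to be polynomial \cite{GG}. For $d\ge3$, the rate of relaxation in the plus phase obtained in \cite{GSi} is $\exp(-c(\log t)^{1/(d-1)})$. For Kac potentials, the analysis of \cite{DOPT} reaches times that grow with the range but are finite at any fixed range. We know of no published phase ordering theorem for a continuous particle system.

We prove such a theorem in every dimension $d\ge2$ and for every $a>e$. Let $n$ be the order of the number of particles within the interaction range, assumed large but fixed. If the initial Poisson densities differ by a relative amount of at least $C\sqrt{(\log n)/n}$, then the state converges to the pure Gibbs phase of the majority type (Theorem~\ref{main}). Up to the logarithm, this bias is the size of the random fluctuations in a single interaction volume. Moreover, for biased data the kinetic equations describe the particle system uniformly in time (Theorem~\ref{uniform}). Thus the two basins of attraction of the kinetic system are those of the infinite particle system.

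The obstacle met on the lattice, the lifetime of a droplet, is removed by an argument specific to the continuum. A configuration can be rotated by many tiny moves of single particles, and each move costs little. Hence a long-lived droplet would have to travel. On the other hand, monotonicity forbids a local perturbation of a pure phase to be felt far away. So droplets cannot be long-lived.

In Section~\ref{S2} we describe the dynamics and its maximal stationary state. Section~\ref{S3} is not perturbative. For any radial Lipschitz potential of finite range and any activity, we show that fast spatial decay in a pure phase implies stretched exponential relaxation (Proposition~\ref{relax}) and dynamical stability of that phase (Theorem~\ref{stable}). The multiscale part of the proof is in the spirit of \cite{FSS,GS}. In Section~\ref{S4} we introduce the scaling, state the main theorems and follow the process for polynomially long times. Section~\ref{S5} supplies the equilibrium estimates, including the coexistence of phases for $a>e$, and Section~\ref{S6} completes the proofs. Two standard facts are recalled in the Appendix. We do not treat arbitrarily small bias at fixed $n$. Nor do we address the existence of an exact critical activity at fixed $n$, cf.~\cite[Remark~1.3]{GH}.

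\section{General framework}\label{S2}

\subsection{Configurations and Gibbs measures}

Throughout, $d\ge2$, $B(x,r)$ is the closed ball, $B_r=B(0,r)$, and $\Lambda^{(1)}$ is the closed $1$-neighborhood of a set $\Lambda$. A configuration is a pair $\gamma=(\gamma^+,\gamma^-)$ of disjoint locally finite subsets of $\R^d$. We write $\gamma\le\eta$ if $\gamma^+\subset\eta^+$ and $\gamma^-\supset\eta^-$. The \emph{flip} exchanges the two types. A \emph{discrepancy} between two configurations is a particle that belongs to exactly one of them. Put
\[
g_x(\gamma)=|\gamma^+\cap B(x,1)|-|\gamma^-\cap B(x,1)|.
\]
If $\gamma\le\eta$, then $g_x(\eta)-g_x(\gamma)$ counts the discrepancies in $B(x,1)$.

Let $\Phi\ge0$ be a radial Lipschitz function that vanishes outside $B_1$, let $z>0$, and set $E(x,\gamma^\pm)=\sum_{y\in\gamma^\pm}\Phi(x-y)$. The energy of a finite configuration is $\sum_{x\in\gamma^+}E(x,\gamma^-)$. Gibbs measures on $\R^d$ or on a torus are defined as usual, relative to two independent Poisson processes of intensity $z$. For a bounded Borel set $\Lambda$, let $\pi_\Lambda$ be the Gibbs measure on $\R^d$ for which $-$ particles are forbidden outside $\Lambda$. Under $\pi_\Lambda$ the particles outside $\Lambda^{(1)}$ form an independent Poisson process. All these measures have the following property.

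\begin{itemize}
\item[(P)] Given $\gamma^\mp$, the set $\gamma^\pm$ is a Poisson process of intensity $ze^{-E(x,\gamma^\mp)}$, restricted to $\Lambda$ in the case of the $-$ particles under $\pi_\Lambda$.
\end{itemize}

\subsection{The dynamics}

Each particle dies at rate $1$, and a $\pm$ particle is born at $x$ at rate $ze^{-E(x,\gamma^\mp)}dx$. This is the dynamics of \cite{FKKO}. We use its graphical construction, cf.~\cite{GK,HLM}.

Consider a Poisson process of \emph{proposals} $(\sigma,x,s,U,\ell)$ in $\{+,-\}\times\R^d\times\R\times[0,1]\times(0,\infty)$, of intensity $z\,dx\,ds\,dU\,e^{-\ell}d\ell$ for each type $\sigma$. A proposal is born at time $s$ and is alive during $[s,s+\ell)$. Start at some time from a configuration whose particles have independent exponential lifetimes. A proposal born later is accepted if $U\le\exp(-E(x,\gamma^{-\sigma}_{s-}))$. The configuration $\gamma_t$ consists of the initial particles and the accepted proposals that are alive at time $t$.

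A \emph{chain} is a sequence of proposals with increasing birth times and with consecutive distances at most $1$. The expected number of chains of $k$ proposals that are born in a given interval of length $t$ and end in $B(x,1)$ is at most $(2z|B_1|t)^k/k!$. Hence each acceptance is decided by a finite recursion. Tracing discrepancies backwards along chains gives the following two properties.

\begin{itemize}
\item[(F)] Let $r\ge C(1+z)(1+t)$, where $C=C(d)$. Outside an event of probability at most $e^{-r/2}$, any two processes that have the same initial particles and proposals in $B(x,r)$ agree in $B(x,1)$ after a time $t$.
\item[(O)] The evolution preserves the order. Deleting $+$ proposals lowers the process, and deleting $-$ proposals raises it.
\end{itemize}

\subsection{The maximal phase}

Let $\Lambda$ be bounded, and ignore the $-$ proposals outside $\Lambda$. The $+$ proposals outside $\Lambda^{(1)}$ are then always accepted, and there are arbitrarily early times at which no proposal in $\Lambda^{(1)}$ is alive. So there is a unique trajectory $(\xi^\Lambda_t)_{t\in\R}$. Its restriction to $\Lambda^{(1)}$ depends only on the proposals in $\Lambda^{(1)}$. By detailed balance, $\xi^\Lambda$ is a stationary reversible process with law $\pi_\Lambda$. We denote its semigroup by $P^\Lambda_t$.

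By (O), $\xi^\Lambda$ decreases as $\Lambda$ grows. Put $\xi=\lim_{L\to\infty}\xi^{B_L}$. The status of each proposal is eventually constant, so $\xi$ obeys the acceptance rule. It is a stationary reversible Markov process for the filtration of past births and deaths. Its semigroup is denoted by $P_t$. Its law $\mu^+$ is a translation invariant Gibbs measure, and $\mu^-$ is the flip of $\mu^+$.

Every Gibbs measure $\nu$ is stochastically dominated by $\pi_\Lambda$, and hence by $\mu^+$. Indeed, $\nu$ is invariant for the dynamics in which the $-$ particles outside $\Lambda$ are frozen, and removing these particles raises the process. We set
\[
\Theta(L)=\pi_{B_L}(g_0)-\mu^+(g_0),
\]
so that
\begin{equation}\label{local}
\PP\bigl(\xi_t^{B(x,L)}\ne\xi_t\text{ in }B(x,1)\bigr)\le\Theta(L).
\end{equation}

\section{Relaxation and stability of a pure phase}\label{S3}

In this section we assume only that, for some $\lambda\ge\lambda_0$,
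\begin{equation}\label{hyp}
z\le\lambda,\qquad \Lip\Phi\le\lambda,\qquad \Theta(L)\le e^{-\sqrt L}\quad\text{for all }L\ge\lambda.
\end{equation}
Here $\lambda_0$ is a large constant. It depends only on $d$, as do the constants $C$ of this section. The last condition is a form of the weak spatial mixing within a phase of \cite{GSi}.

\begin{proposition}\label{relax}
Let $\alpha=1/(10d+23)$. For all $x\in\R^d$ and $t\ge\lambda^{1/\alpha}$,
\[
\|P_tg_x-\mu^+(g_x)\|_{L^2(\mu^+)}\le\exp(-t^\alpha).
\]
\end{proposition}

The proof rests on a canonical path estimate, cf.~\cite{DS}, in which the path follows a symmetry of the measure. The Dirichlet form of $P^\Lambda_t$ is
\[
\mathcal E(G)=\int\sum_{y\in\gamma}\bigl(G(\gamma)-G(\gamma\setminus y)\bigr)^2\,d\pi_\Lambda(\gamma),
\]
where the sum runs over the particles of both types.

\begin{lemma}\label{rotation}
Let $L\ge\lambda^2$ and $\Lambda=B_L$. Let $R$ be the rotation by the angle $\pi$ in the plane of the first two coordinates. If $G\in L^4(\pi_\Lambda)$ depends only on the particles in $B_{L+1}$, then
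\[
\|G-G\circ R\|_2^2\le L^{5d+10}\mathcal E(G)+4e^{-L/2}\|G\|_4^2.
\]
\end{lemma}

\begin{proof}
We disregard the particles outside $B_{L+1}$. Put $N=L^{d+1}$ and $k=\lceil L^{2d+4}\rceil$. The number $|\gamma|$ of particles is dominated by a Poisson variable of mean $C\lambda L^d$, so $\pi_\Lambda(|\gamma|>N)\le e^{-L}$. By the Cauchy--Schwarz inequality, this event contributes at most the second term.

Write $R=R_1^k$, where $R_1$ is the rotation by $\pi/k$. Both $\pi_\Lambda$ and $|\gamma|$ are invariant under $R_1$. Hence the remaining contribution is at most
\begin{equation}\label{onestep}
k^2\int_{|\gamma|\le N}\bigl(G(R_1\gamma)-G(\gamma)\bigr)^2\,d\pi_\Lambda(\gamma).
\end{equation}
Fix the numbers of particles of each type and enumerate the particles. Let $\gamma^{(i)}$ be obtained from $\gamma$ by applying $R_1$ to the first $i$ of them. The map $\gamma\mapsto\gamma^{(i)}$ preserves the Lebesgue measure and changes the energy by at most $N^2\lambda\pi(L+1)/k\le1$. So the law of $\gamma^{(i)}$ is at most $e$ times the law of $\gamma$.

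Let $\nabla_iG$ be the change of $G$ when the $i$th particle is deleted. After this deletion $\gamma^{(i-1)}$ and $\gamma^{(i)}$ coincide. Therefore
\[
\bigl(G(R_1\gamma)-G(\gamma)\bigr)^2\le2N\sum_i\Bigl[(\nabla_iG)^2(\gamma^{(i-1)})+(\nabla_iG)^2(\gamma^{(i)})\Bigr].
\]
Thus \eqref{onestep} is at most $4eNk^2\mathcal E(G)\le L^{5d+10}\mathcal E(G)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relax}]
Let $L\ge\lambda^2$ and $\Lambda=B_L$. By translation invariance we may take $x=(L/2,0,\dots,0)$. Put $D=B(x,L/4)\subset\Lambda$, so that $\xi\le\xi^\Lambda\le\xi^D$. The number of proposals alive in a unit ball has $L^4$-norm at most $C\lambda$. Hence, by \eqref{local} and \eqref{hyp}, the variables $g_x(\xi_s)$, $g_x(\xi^\Lambda_s)$ and $g_x(\xi^D_s)$ differ in $L^2$ by at most $C\lambda e^{-\sqrt L/8}$. The same holds for $-x$ and $-D$.

The processes $g_x(\xi^D_s)$ and $g_{-x}(\xi^{-D}_s)$ depend on disjoint sets of proposals, so they are independent. With $\beta_L=C\lambda^2e^{-\sqrt L/8}$ we obtain, for \emph{all} $s\ge0$,
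\begin{gather}
\Cov\bigl(g_x(\xi^\Lambda_0),g_{-x}(\xi^\Lambda_s)\bigr)\le\beta_L,\label{far}\\
\Cov\bigl(g_x(\xi_0),g_x(\xi_s)\bigr)\le\Cov\bigl(g_x(\xi^\Lambda_0),g_x(\xi^\Lambda_s)\bigr)+\beta_L.\label{near}
\end{gather}

Let $G_t=P^\Lambda_tg_x-\pi_\Lambda(g_x)$, so that $\|G_t\|_4\le C\lambda$. The semigroup is self-adjoint and commutes with $R$, and $g_x\circ R=g_{-x}$. Hence \eqref{far} gives $\langle G_t,G_t\circ R\rangle\le\beta_L$. By Lemma~\ref{rotation},
\[
2\|G_t\|_2^2-2\beta_L\le\|G_t-G_t\circ R\|_2^2\le L^{5d+10}\mathcal E(G_t)+\beta_L.
\]
Since $\frac{d}{dt}\|G_t\|_2^2=-2\mathcal E(G_t)$, it follows that
\[
\|G_t\|_2^2\le C\lambda^2\exp(-t/L^{5d+10})+2\beta_L.
\]
By \eqref{near} with $s=2t$, we have $\|P_tg_x-\mu^+(g_x)\|_2^2\le\|G_t\|_2^2+\beta_L$. It remains to take $L=t^{1/(5d+11)}$.
\end{proof}

Let now $\gamma_t$ start at time $0$ from two independent Poisson processes with intensities at most $\lambda$, independent of the proposals. Put
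\[
\Delta(t)=\sup_x\PP\bigl(\gamma_t\ne\xi_t\text{ in }B(x,1)\bigr).
\]

\begin{theorem}\label{stable}
Let $A=(2d+5)/\alpha$ and $K=2dA^2+1$. If $\Delta(t_0)\le t_0^{-K}$ for some $t_0\ge\lambda^2$, then
\[
\Delta(t)\le\exp\bigl(-\tfrac12t^{1/A^2}\bigr)\qquad\text{for all }t\ge t_0^A.
\]
\end{theorem}

Together with Proposition~\ref{relax}, the next lemma shows that a defect is erased in a time polynomial in its volume.

\begin{lemma}\label{erase}
Let $D$ be a bounded Borel set and $T>2t>0$. There are processes $\underline\eta\le\xi\le\overline\eta$, depending only on the proposals, with the following properties.

(i) Let $\tilde\gamma$ be any process started at time $t$. Suppose that all discrepancies between $\tilde\gamma_t$ and $\xi_t$ lie in $D$, and that the particles of $\tilde\gamma_t$ which are not in $\xi_t$ die before time $2t$. Then $\underline\eta_T\le\tilde\gamma_T\le\overline\eta_T$.

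(ii) For every $x$,
\[
\PP\bigl(\underline\eta_T\ne\overline\eta_T\text{ in }B(x,1)\bigr)\le2e^{z|D^{(1)}|(t+1)}\|P_{T-2t}g_x-\mu^+(g_x)\|_2.
\]
\end{lemma}

\begin{proof}
Delete the $+$ proposals in $D^{(1)}$ that are alive at some time in $[t,2t]$. Let $\underline\eta$ be the trajectory $\xi$ constructed from the remaining proposals. Define $\overline\eta$ in the same way, deleting $-$ proposals instead. Then $\underline\eta\le\xi\le\overline\eta$ by (O).

(i) Let $Y=\tilde\gamma^-_t\setminus\xi^-_t\subset D$. The inclusions $\underline\eta^+\subset\tilde\gamma^+$ and $\tilde\gamma^-\subset\underline\eta^-\cup Y$ hold at time $t$. A $+$ proposal accepted by $\underline\eta$ during $[t,2t]$ lies outside $D^{(1)}$, so it does not interact with $Y$. After time $2t$ the particles of $Y$ are dead. By induction along chains, both inclusions persist. This gives $\underline\eta_T\le\tilde\gamma_T$, and the other inequality is symmetric.

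(ii) Let $H$ be the event that no proposal is deleted in the definition of $\underline\eta$. It is determined at time $2t$, and $\PP(H)=\exp(-z|D^{(1)}|(t+1))$. The law of $\underline\eta$ is that of $\xi$ given $H$. By the Markov property,
\[
|\EE g_x(\underline\eta_T)-\mu^+(g_x)|\le\PP(H)^{-1}\|P_{T-2t}g_x-\mu^+(g_x)\|_2.
\]
The same holds for $\overline\eta$. The probability in (ii) is at most $\EE g_x(\overline\eta_T)-\EE g_x(\underline\eta_T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
We show that if $t\ge\lambda^2$ and $\Delta(t)\le t^{-K}$, then
\begin{equation}\label{step}
\Delta(T)\le e^{-t/2}\qquad\text{for }t^A\le T\le t^{A^2}.
\end{equation}
Since $e^{-t/2}\le t^{-AK}$, the assumption then holds at time $t^A$, and the theorem follows by iteration.

Fix $x$, and put $W=B(x,T^2)$ and $k=\lceil t\rceil$. Consider the points $y$ of the grid $d^{-1/2}\Z^d$ in $W^{(1)}$. Their number is $J\le Ct^{2dA^2}$, and the balls $B(y,1)$ cover $W$. Let $X_y$ be the indicator that $\gamma_t\ne\xi_t$ in $B(y,1)$. Define $\tilde X_y$ in the same way, with $\xi$ replaced by $\xi^{B(y,t^2)}$ and with $\gamma$ built only from the initial particles and proposals in $B(y,t^2)$.

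By (F) and \eqref{local}, $\PP(X_y\ne\tilde X_y)\le2e^{-t}$. In particular, $\EE\tilde X_y\le2t^{-K}$. The variables $\tilde X_y$ at points with mutual distances greater than $3t^2$ are independent. So the probability that $\tilde X_y=1$ at $k$ such points is at most $(2Jt^{-K})^k\le e^{-t}$. Hence, outside an event of probability $(2J+1)e^{-t}$, all discrepancies in $W$ at time $t$ lie in a union $D$ of $k$ balls of radius $3t^2+1$ centered at grid points.

There are at most $J^k\le e^{t^2}$ such sets $D$, and each satisfies $z|D^{(1)}|(t+1)\le t^{2d+3}$. By Lemma~\ref{erase}(ii) and Proposition~\ref{relax}, the probability that $\underline\eta_T\ne\overline\eta_T$ in $B(x,1)$ for at least one of these sets is at most
\[
2\exp\bigl(t^2+t^{2d+3}-(T-2t)^\alpha\bigr)\le e^{-t}.
\]
The probability that some particle of $\gamma_t$ in $W$ is still alive at time $2t$ is at most $C\lambda|W|e^{-t}$.

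Let $\tilde\gamma$ start at time $t$ from $\gamma_t$ in $W$ and from $\xi_t$ outside $W$. Outside the exceptional events above, Lemma~\ref{erase}(i) gives $\tilde\gamma_T=\xi_T$ in $B(x,1)$. By (F), $\tilde\gamma_T=\gamma_T$ in $B(x,1)$ with probability at least $1-e^{-t}$. Altogether $\Delta(T)\le Ct^{2dA^2+1}e^{-t}$, which implies \eqref{step}.
\end{proof}

\section{Lebowitz--Penrose scaling}\label{S4}

Let $\phi\ge0$ be radial, Lipschitz and compactly supported, with $\beta=\int\phi>0$. The rescaled model of \cite{FKKO} has potential $\eps^d\phi(\eps\,\cdot)$, activity $z$ and death rate $m$. Put $a=z\beta/m$. After a change of the units of length and time and a normalization of $\phi$, it becomes the model of Section~\ref{S2} with
\[
\Phi=\phi/n,\qquad\text{activity }an,\qquad\operatorname{supp}\phi\subset B_1,\qquad\int\phi=1.
\]
Here $n$ is a constant multiple of $\eps^{-d}$. With $F(r)=ae^{-r}$, the kinetic equations read
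\begin{equation}\label{kinetic}
\partial_t\rho^\pm_t=-\rho^\pm_t+F(\phi*\rho^\mp_t).
\end{equation}
They have a unique global solution for bounded non-negative data \cite[Theorem~4.7]{FKKO}.

From now on $a>e$. By \cite[Proposition~5.1 and the proof of Theorem~5.2]{FKKO}, the map $F\circ F$ has exactly three fixed points $x_1<x_2<x_3$, and
\begin{equation}\label{roots}
F(x_1)=x_3,\qquad F(x_3)=x_1,\qquad F(x_2)=x_2>1,\qquad x_1x_3<1.
\end{equation}
The homogeneous equilibria of \eqref{kinetic} are the stable node $r_*=(x_3,x_1)$, its flip $(x_1,x_3)$, and the saddle $(x_2,x_2)$. We use the maximum norm on $\R^2$.

Fix $\varrho\ge a$. Let $\gamma_0^\pm$ be independent Poisson processes with intensities $n\rho_0^\pm(x)$, where $0\le\rho^\pm_0\le\varrho$. The \emph{bias} is
\[
b=\min\{1,\ \inf\rho^+_0-\sup\rho^-_0\}.
\]
Constants may now depend on $d$, $\phi$, $a$ and $\varrho$, but not on $n$.

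\begin{theorem}\label{main}
Let $d\ge2$ and $a>e$. There are $c>0$, $C$ and $n_0$ such that the following holds for every $n\ge n_0$. The Gibbs measures $\mu^+$ and $\mu^-$ are different. If $b\ge C\sqrt{(\log n)/n}$, then
\[
\sup_x\PP\bigl(\gamma_t\ne\xi_t\text{ in }B(x,1)\bigr)\le\exp(-t^c)\qquad\text{for all }t\ge n^{1/c}.
\]
In particular, the law of $\gamma_t$ converges to $\mu^+$ in total variation on every bounded set. Almost surely, $\gamma_t$ and $\xi_t$ coincide on any given bounded set for all large $t$.
\end{theorem}

\begin{theorem}\label{uniform}
Let $d\ge2$ and $a>e$. Let $\rho_0^\pm$ be fixed with $b>0$, and let $\rho^\pm_t$ solve \eqref{kinetic}. For all bounded measurable functions $\theta^\pm$ with compact support,
\begin{equation}\label{lln}
\lim_{n\to\infty}\ \sup_{t\ge0}\ \EE\Bigl|\frac1n\sum_{y\in\gamma^\pm_t}\theta^\pm(y)-\int\theta^\pm\rho_t^\pm\Bigr|=0.
\end{equation}
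Consequently, the renormalized generating functionals satisfy
\[
\EE\prod_{x\in\gamma_t^+}\Bigl(1+\frac{\theta^+(x)}n\Bigr)\prod_{y\in\gamma_t^-}\Bigl(1+\frac{\theta^-(y)}n\Bigr)\longrightarrow\exp\int\bigl(\theta^+\rho^+_t+\theta^-\rho^-_t\bigr)
\]
as $n\to\infty$, uniformly in $t\in[0,\infty)$.
\end{theorem}

\begin{remark}
The opposite bias leads to $\mu^-$. Some bias is necessary: if $\rho^+_0=\rho^-_0$, then the law of $\gamma_t$ is invariant under the flip and can converge to neither phase.
\end{remark}

Both theorems are proved in Section~\ref{S6}. The first step is to follow the process for polynomially long times. The \emph{profile} of a configuration is the pair $u_\gamma=(u^+_\gamma,u^-_\gamma)$ of functions
\[
u^\pm_\gamma(x)=E(x,\gamma^\pm)=\frac1n\sum_{y\in\gamma^\pm}\phi(x-y).
\]
Pairs of functions are ordered by $U\le V$ if $U^+\le V^+$ and $U^-\ge V^-$. We write $u_t=u_{\gamma_t}$.

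\begin{proposition}\label{kinreg}
For every $\zeta>0$ and $p\ge1$ there is a $C$ such that, if $n$ is large and $b\ge C\sqrt{(\log n)/n}$, then
\[
\PP\bigl(|u_t(x)-r_*|>\zeta\bigr)\le n^{-p}\qquad\text{for all }x\text{ and }C\log(2/b)\le t\le n^p.
\]
\end{proposition}

We first examine the homogeneous equations with a small forcing.

\begin{lemma}\label{ode}
For every $\zeta>0$ there is a $C$ with the following property. Let $0<b\le1$, let $q$ be a constant with $|q|\le b/C$, and let
\begin{equation}\label{forced}
\dot r^+=-r^++F(r^-)-q,\qquad\dot r^-=-r^-+F(r^+)+q,
\end{equation}
with $r(0)\in[0,\varrho]^2$ and $r^+(0)-r^-(0)\ge b$. Then $|r(t)-r_*|\le\zeta$ for $t\ge C\log(2/b)$.
\end{lemma}

\begin{proof}
For small $|q|$ the square $[0,\varrho+1]^2$ is invariant. Put $w=r^+-r^-$ and $s=r^++r^-$. For some $\vartheta$ between $r^-$ and $r^+$,
\[
\dot w=(F(\vartheta)-1)w-2q,\qquad\dot s=-s+2F(s/2)+O(|w|).
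\]
The function $-s+2F(s/2)$ vanishes at $2x_2$ and has derivative at most $-1$. Hence $|s-2x_2|\le C(e^{-t}+w_0)$ as long as $|w|\le w_0$. We can therefore choose $w_0>0$ and $T_1$ so that $F(\vartheta)-1\ge\kappa:=(x_2-1)/2$ for $t\ge T_1$, as long as $|w|\le w_0$.

On $[0,T_1]$ we have $w\ge be^{-T_1}-2|q|\ge be^{-T_1}/2\ge4|q|/\kappa$, provided $C$ is large. Afterwards $\dot w\ge\kappa w/2$ until $w$ reaches $w_0$. So $w\ge w_0$ at some time before $C\log(2/b)$.

For $q=0$ the vector field has divergence $-2$. By the theorems of Poincar\'e--Bendixson and Bendixson, every orbit converges to an equilibrium. An orbit with $w>0$ returns to $\{w\ge w_0\}$ at arbitrarily late times, so its limit is $r_*$. This point is linearly stable by \eqref{roots}. Hence it attracts the compact set $\{w\ge w_0\}\cap[0,\varrho+1]^2$ uniformly. For small $|q|$, the orbits of \eqref{forced} starting in this set then enter the $\zeta$-neighborhood of $r_*$ within a bounded time and stay there.
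\end{proof}

\begin{proof}[Proof of Proposition \ref{kinreg}]
Let $\theta$ be bounded with compact support. Compensating the sum over the surviving initial particles and accepted proposals gives
\begin{equation}\label{duhamel}
\frac1n\sum_{y\in\gamma^\pm_t}\theta(y)=\int\theta\Bigl(e^{-t}\rho^\pm_0+\int_0^te^{-(t-s)}F(u^\mp_s)\,ds\Bigr)+M^\pm_t(\theta).
\end{equation}
For fixed $t$, the error is the final value of a martingale indexed by the birth time, with lifetimes revealed at birth. Its jumps and its predictable variance are $O(1/n)$, uniformly in $t$. By Lemma~\ref{bernstein},
\begin{equation}\label{mart}
\EE|M^\pm_t(\theta)|\le Cn^{-1/2},\qquad\PP\bigl(|M^\pm_t(\theta)|>\delta\bigr)\le2e^{-c\delta^2n}\quad(0<\delta\le1).
\end{equation}
We write $M^\pm_s(y)=M^\pm_s(\phi(y-\cdot))$.

Fix $x$ and $t\le n^p$. Put $R=n^{p+1}$ and $\delta=C_1\sqrt{(\log n)/n}$. Consider the set of $(y,s)\in B(x,R)\times[0,t]$ with $|M_s(y)|>\delta$. If $C_1$ is large, then by \eqref{mart} and Markov's inequality, with probability at least $1-n^{-p}$ this set has measure at most $\delta$ and does not contain $(x,t)$. We work on this event.

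Let $v=u-M$, which is non-negative by \eqref{duhamel}, and let
\[
\psi^\pm_s=\int_0^se^{-(s-s')}\phi*\bigl(F(u^\mp_{s'})-F(v^\mp_{s'})\bigr)\,ds'.
\]
Then $|\psi|\le C\delta$ on $B(x,R-1)\times[0,t]$. The pair $w=v-\psi$ solves
\[
\partial_sw^\pm=-w^\pm+\phi*F(w^\mp+\psi^\mp),\qquad w^\pm_0=\phi*\rho^\pm_0.
\]
Let $\tilde w$ solve the same system with $\psi$ set to zero outside $B(x,R-1)$, where we put $F(r)=a$ for $r<0$. Iterating the integral equations $k=\lfloor R\rfloor-2$ times gives $|w_t(x)-\tilde w_t(x)|\le a(at)^k/k!\le\delta$. Hence $|u_t(x)-\tilde w_t(x)|\le C\delta$.

On the whole space, $\tilde w$ solves the order-preserving system $\partial_s\tilde w^\pm=-\tilde w^\pm+\phi*F(\tilde w^\mp)$ up to an error of at most $C\delta$. So it lies between two solutions of \eqref{forced}. The lower one has $q=C\delta$ and starts from $(\inf\rho_0^+,\sup\rho^-_0)$. The upper one has $q=-C\delta$ and starts from $(\varrho,0)$. Lemma~\ref{ode} with $\zeta/2$ completes the proof.
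\end{proof}

\section{Equilibrium: the two phases}\label{S5}

The aim of this section is to identify $\mu^+$ and to verify \eqref{hyp}.

\begin{proposition}\label{static}
For every $\zeta>0$ there is a $c>0$ such that, for all large $n$,

(i) $\mu^+\bigl(|u_\gamma(x)-r_*|>\zeta\bigr)\le e^{-cn}$ for every $x$;

(ii) $\Theta(L)\le e^{-\sqrt L}$ for every $L\ge n$.
\end{proposition}

\subsection{Rare events}

Let $\pi$ be the Gibbs measure on a torus of large integer side. For a site $i\in\Z^d$ put $Q_i(R)=i+[-R,R]^d$ and $Q_i=Q_i(\frac12)$. A family of events $(\mathcal A_i)$ is called \emph{rare} if there is a $c>0$ such that
\[
\PP\Bigl(\bigcap_{i\in S}\mathcal A_i\Bigr)\le e^{-cn|S|}
\]
for all finite sets $S$ of sites, all large $n$ and all large volumes. Unless stated otherwise, the measure is $\pi$. It suffices to check the bound for sets $S$ whose points are further apart than a given constant. By the pigeonhole principle, a finite union of rare families is rare, and so is the family $(\bigcup_{|j-i|\le M}\mathcal A_j)$ for fixed $M$.

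A configuration is \emph{$\delta$-regular} at $i$ if it has at most $2\cdot3^dan$ particles of each type in $Q_i(\frac32)$, and
\begin{equation}\label{approx}
|u^\pm_\gamma-\phi*F(u^\mp_\gamma)|\le\delta
\end{equation}
on $Q_i$. A \emph{solution} is a pair $U$ of bounded non-negative continuous functions on $\R^d$ with $U^\pm=\phi*F(U^\mp)$. Taking suprema and infima gives $\sup U^\pm\le F(F(\sup U^\pm))$. It follows that $x_1\le U^\pm\le x_3$ for every solution.

The bound on the number of particles makes profiles bounded and Lipschitz, uniformly in $n$. Hence any sequence of profiles that satisfy such a bound and \eqref{approx} on growing boxes, with $\delta\to0$, has a subsequence that converges locally uniformly to a solution. We refer to this fact as \emph{compactness}.

\begin{lemma}\label{regular}
For each $\delta>0$, failure of $\delta$-regularity at $i$ is rare. The same holds under $\pi_\Lambda$ for the sites with $Q_i(\frac32)\subset\Lambda$.
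\end{lemma}

\begin{proof}
We treat each type separately. By (P), given $\gamma^\mp$, the set $\gamma^\pm$ is Poisson with intensity $nF(u^\mp_\gamma)\le an$. So $u^\pm_\gamma(x)$ has conditional mean $\phi*F(u^\mp_\gamma)(x)$. When the bound on the number of particles holds, it suffices to check \eqref{approx} with $\delta/2$ on a fixed finite set of points. By Lemma~\ref{bernstein}, the conditional probability of failure is at most $e^{-cn}$. Failures at distant sites are conditionally independent.
\end{proof}

\begin{lemma}\label{saddle}
There are $\zeta_0>0$ and $R_0$ such that the events $\{|u^-_\gamma-x_2|\le\zeta_0\text{ on }Q_i(R_0)\}$ are rare.
\end{lemma}

\begin{proof}
Let $W(r)=r+r\log(a/r)+F(r)$. Then $W'(x_2)=0$ and $W''(x_2)=x_2-1/x_2>0$. Fix $r>0$ with $W(r)>W(x_2)$.

Put $Q=Q_i(R_0-1)$. Integrate out $\gamma^+$ and condition on $\gamma^-\setminus Q$. Then $k$ particles in $Q$ have the weight
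\[
\frac{(an)^k}{k!}\exp\Bigl(n\int_{Q_i(R_0)}F(u^-_\gamma)\Bigr)\,dy_1\cdots dy_k,
\]
and
\[
\int_{Q_i(R_0-2)}u^-_\gamma\le\frac kn\le\int_{Q_i(R_0)}u^-_\gamma.
\]
On the event in question, $k/(n|Q|)=x_2+O(\zeta_0+1/R_0)$. Since $k!\ge(k/e)^k$, the weight of this event is at most $\exp\bigl(n|Q|(W(x_2)+O(\zeta_0+1/R_0))\bigr)$.

To bound the total weight from below, apply Jensen's inequality with respect to the Poisson process of intensity $rn$ in $Q$. Under this process $\EE F(u^-_\gamma(x))\ge F(r)$ for $x\in Q_i(R_0-2)$, and $F\ge0$ elsewhere. So the total weight is at least $\exp\bigl(n|Q|(W(r)-O(1/R_0))\bigr)$.

For small $\zeta_0$ and large $R_0$, the conditional probability is therefore at most $e^{-cn}$. The events at distant sites are determined by $\gamma^-\setminus Q$, and the claim follows by successive conditioning.
\end{proof}

\subsection{Two independent copies}

We use a cluster representation of two replicas, of the kind introduced in \cite{vdB,CMR}; see also \cite{She}. Let $\gamma$ and $\gamma'$ be independent Gibbs configurations. Their \emph{superposition} is $(\gamma^+\cup\gamma'^+,\gamma^-\cup\gamma'^-)$. Give a particle the label
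\[
\tau=+1\ \text{ on }\gamma^+\cup\gamma'^-,\qquad\tau=-1\ \text{ on }\gamma'^+\cup\gamma^-.
\]
Two particles of opposite types lie in the same copy exactly when their labels differ. Put $f=1-e^{-\phi/n}\le\phi/n$. Given the superposition, the labels have the weight
\[
\prod_{\{x,y\}}\bigl(1-f(x-y)+f(x-y)\mathbf 1_{\tau(x)=\tau(y)}\bigr),
\]
where the product runs over the pairs of opposite types. Given $\gamma$ and $\gamma'$, declare each pair of opposite types and equal labels \emph{open} with probability $f(x-y)$, independently. Expanding the product gives the following property.

\begin{itemize}
\item[(C)] On a torus, given the superposition and the open pairs, the open clusters carry independent uniform labels. In $\R^d$, suppose that both measures are Gibbsian in a bounded set $\Lambda$, and condition also on both copies outside $\Lambda$. Then the same holds for the clusters contained in $\Lambda$.
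\end{itemize}

We write $U\le_\zeta V$ on a set if $U^+\le V^++\zeta$ and $U^-\ge V^--\zeta$ there. Two profiles are \emph{$\zeta$-comparable} on a set if $U\le_\zeta V$ on that set or $V\le_\zeta U$ on that set.

\begin{lemma}\label{compare}
Let $\zeta,R>0$, and let $T$ be the flip or a translation by a vector of length at most $1$. The events that $u_\gamma$ and $u_{T\gamma}$ are not $\zeta$-comparable on $Q_i(R)$ are rare.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $U,U',V,V'$ be solutions with $V\ge U$, $V\ge U'$ and $V+V'=U+U'$. We claim that $U\le U'$ or $U'\le U$.

Since $V^-\le\min(U^-,U'^-)$ and $F$ is strictly convex, the continuous function
\[
F(V^-)+F(V'^-)-F(U^-)-F(U'^-)
\]
is non-negative, and it vanishes only where $V^-=\min(U^-,U'^-)$. Its convolution with $\phi$ is $V^++V'^+-U^+-U'^+=0$. So it vanishes everywhere, and we may assume that $V^-(0)=U^-(0)$.

Let $O=\{\phi>0\}$, an open symmetric set. If $V^-(x)=U^-(x)$, then the equations and $V\ge U$ give $V^+=U^+$ on $x+O$, and then $V^-=U^-$ on $x+O+O$. The last set contains a ball of fixed radius around $x$. Hence $V=U$, and so $U\ge U'$.

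\emph{Step 2.} Let $\gamma,\gamma'$ be independent with law $\pi$. Let $\mathcal N_i$ be the event that $u_\gamma$ and $u_{\gamma'}$ are not $\zeta$-comparable on $Q_i(R)$. We show that $(\mathcal N_i)$ is rare.

By Step 1 and compactness, there are an integer $M$ and a $\delta>0$ with the following property. Suppose that $\gamma,\gamma'$ are $\delta$-regular at all sites of $Q_i(M)$; call this event $\mathcal R_i$. Suppose also that a pair $\hat\gamma,\hat\gamma'$ has the same superposition and satisfies, on $Q_i(M)$, both \eqref{approx} and
\begin{equation}\label{above}
u_\gamma\le u_{\hat\gamma},\qquad u_{\gamma'}\le_\delta u_{\hat\gamma}.
\end{equation}
Then $\mathcal N_i$ does not occur.

By Lemma~\ref{regular}, it suffices to prove that $(\mathcal N_i\cap\mathcal R_i)$ is rare. Take a set $S$ for which the boxes $Q_i(M+1)$, $i\in S$, are disjoint. We may restrict attention to superpositions with at most $C_Mn$ particles in each of these boxes. Call a cluster \emph{large} if it has more than $k$ particles in the union of the boxes, and \emph{small} otherwise. There are at most $C_Mn|S|/k$ large clusters.

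Let $(\hat\gamma,\hat\gamma')$ be obtained by setting $\tau=+1$ on all large clusters. Put
\[
Z^\pm(x)=\frac1n\sum_y\tau(y)\phi(x-y),
\]
where $y$ runs over the particles of type $\pm$ in small clusters. Then $\hat\gamma\ge\gamma$, and
\[
u^+_{\hat\gamma}-u^+_{\gamma'}\ge Z^+,\qquad u^-_{\gamma'}-u^-_{\hat\gamma}\ge Z^-.
\]
So \eqref{above} holds if $|Z^\pm|\le\delta$ on $Q_i(M)$. Hence, on $\bigcap_{i\in S}(\mathcal N_i\cap\mathcal R_i)$, one of the following occurs for at least half of the sites $i\in S$:
\begin{itemize}
\item[(a)] $\hat\gamma$ or $\hat\gamma'$ violates \eqref{approx} somewhere in $Q_i(M)$;
\item[(b)] $|Z^+|$ or $|Z^-|$ exceeds $\delta$ somewhere in $Q_i(M)$.
\end{itemize}

The relabeling is at most $2^{C_Mn|S|/k}$-to-one. By (C) and Lemma~\ref{regular}, the first alternative has probability at most $2^{C_Mn|S|/k+|S|}e^{-cn|S|}$, with $c$ independent of $k$. We fix $k$ so large that this is at most $e^{-cn|S|/2}$ for large $n$.

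In the second alternative, the functions $Z^\pm$ are uniformly Lipschitz on the boxes. So $|Z^\pm|>\delta/2$ at a point of a fixed finite net in each box concerned. There are at most $C^{|S|}$ choices of the boxes, points, types and signs. For each choice, the signed sum of these values is at least $\delta|S|/4$. It has the form $\sum_{\mathcal C}\tau(\mathcal C)w_{\mathcal C}$, where $\mathcal C$ runs over the small clusters, $|w_{\mathcal C}|\le\|\phi\|_\infty k/n$ and $\sum|w_{\mathcal C}|\le C|S|$. By (C) and Hoeffding's inequality, this has probability at most $e^{-cn|S|/k}$. Thus $(\mathcal N_i)$ is rare.

\emph{Step 3.} By Lemma~\ref{regular}, we may assume that $\gamma$ is $1$-regular at all sites of $Q_i(R+2)$ for $i\in S$. The possible profiles on $Q_i(R+1)$ then split into a bounded number $J$ of classes of diameter at most $\zeta/2$ in the uniform norm. Choose a class for each $i\in S$. Let $\mathcal B$ be the event that the profiles lie in these classes and that the event of the lemma occurs at every $i\in S$.

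If $\gamma,\gamma''\in\mathcal B$, then $u_\gamma$ and $u_{T\gamma''}$ are not $\zeta/2$-comparable on any $Q_i(R)$, $i\in S$. Since $\pi$ is invariant under $T$, Step 2 with $\zeta/2$ gives $\pi(\mathcal B)^2\le e^{-cn|S|}$. It remains to sum over the $J^{|S|}$ choices of classes.
\end{proof}

\subsection{Identification of the phases}

Fix $\zeta>0$. Call a site $i$ \emph{plus} if $|u_\gamma-r_*|\le\zeta$ on $Q_i$, \emph{minus} if it is plus for the flipped configuration, and \emph{neutral} otherwise.

\begin{lemma}\label{neutral}
The events that $i$ is neutral are rare.
\end{lemma}

\begin{proof}
Call $i$ \emph{$k$-good} if the following hold:
\begin{itemize}
\item all sites of $Q_i(k)$ are $1/k$-regular;
\item the event of Lemma~\ref{saddle} fails at all sites of $Q_i(k)$;
\item on $Q_i(k)$, the profile is $1/k$-comparable with its flip and with its translates by $2^{-l}$, $0\le l\le k$, along each coordinate axis.
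\end{itemize}
For each $k$, failure to be $k$-good is rare by Lemmata~\ref{regular}--\ref{compare}. So it suffices to find a $k$ for which $k$-good sites are not neutral.

Suppose that there is no such $k$. Compactness gives a solution $U$ that is neither $r_*$ nor its flip. It is comparable with its flip and with all the above translates, and
\begin{equation}\label{nosaddle}
\sup_{Q_i(R_0)}|U^--x_2|\ge\zeta_0\qquad\text{for every }i.
\end{equation}
We may assume that $U^+\ge U^-$. For each axis, one of the two directions of comparison holds for infinitely many $l$, so $U$ is monotone along that axis. After reflections, $U$ is non-decreasing in every coordinate.

As $j\to\infty$, the translates $U(\cdot-(j,\dots,j))$ then decrease locally uniformly to a constant solution $\overline U\le U$ with $\overline U^+\ge\overline U^-$. By \eqref{nosaddle}, $\overline U\ne(x_2,x_2)$. Hence $U\ge\overline U=r_*$. Since $U^+\le x_3$ and $U^-\ge x_1$, we get $U=r_*$, a contradiction.
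\end{proof}

\begin{proof}[Proof of Proposition \ref{static}]
We may take $\zeta$ so small that $2\zeta<x_3-x_1$ and $\kappa^2:=(x_1+\zeta)(x_3+\zeta)<1$. Two sites are adjacent if their cubes intersect. A plus site is then never adjacent to a minus site.

\emph{Step 1: a plus phase.} On bounded sets the torus measures have bounded densities with respect to the Poisson measure. So they have a local limit point $\pi_\infty$. It is a Gibbs measure, it is invariant under the flip, and it satisfies the bound of Lemma~\ref{neutral}.

By Lemma~\ref{peierls}, the non-neutral sites have a unique infinite component $\mathcal G$, which is entirely plus or entirely minus. The first case is a tail event of probability $\frac12$. Conditioning on it gives a Gibbs measure $\nu\le2\pi_\infty$. Under $\nu$ neutral sites are rare, and Lemma~\ref{peierls} gives
\begin{equation}\label{nuplus}
\nu(i\text{ is not plus})\le Ce^{-cn}.
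\end{equation}

\emph{Step 2: reduction to percolation.} Let $L\ge n$ and $\Lambda=B_L$. Let $\gamma$ and $\gamma'$ be independent with laws $\pi_\Lambda$ and $\nu$. The difference $g_0(\gamma)-g_0(\gamma')$ is the sum of the labels in $B_1$. By (C), the clusters contained in $\Lambda$ contribute zero on average. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{perc}
\pi_\Lambda(g_0)-\nu(g_0)\le Cn\,\PP(\mathcal P)^{1/2},
\end{equation}
where $\mathcal P$ is the event that an open path with label $+1$ joins $B_1$ to $\Lambda^c$. Such a path alternates between $\gamma^+$ and $\gamma'^-$.

Call a site $i\in B_{3L/4}$ \emph{high} if $u^+_\gamma>x_3+\zeta$ somewhere in $Q_i$, or if one of the copies has more than $2\cdot3^dan$ particles of one type in $Q_i$. Every solution has $U^+\le x_3$. So compactness, Lemma~\ref{regular} and (P) show that high sites are rare.

Partition $\Z^d$ into cubic blocks of side $M=\lceil C_2\log n\rceil$. The \emph{enlargement} of a block is its union with the adjacent blocks. Call a block \emph{defective} in each of the following cases:
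\begin{itemize}
\item[(a)] its enlargement contains a high site or a site that is neutral for $\gamma'$;
\item[(b)] its enlargement lies in $B_{3L/4}$, contains no high site and consists of plus sites of $\gamma'$, and an open self-avoiding path with label $+1$ and $M$ steps starts in one of the cubes of the block.
\end{itemize}
In a region as in (b) we have
\[
\sum_{y\in\gamma'^-}f(x-y)\le u^-_{\gamma'}(x)\le x_1+\zeta,\qquad\sum_{y\in\gamma^+}f(x-y)\le u^+_\gamma(x)\le x_3+\zeta.
\]
So, given $\gamma$ and $\gamma'$, the expected number of paths in (b) is at most $CnM^d\kappa^M$. This is at most $1/n$ if $C_2$ is large. These events are conditionally independent for blocks with disjoint enlargements. Together with the rarity of the sites in (a), this shows that any $j$ given blocks are all defective with probability at most $p_n^j$, where $p_n\to0$ uniformly in $L$.

\emph{Step 3: conclusion.} By Lemma~\ref{peierls}, the non-defective blocks have a unique infinite component $\mathcal G'$. Their enlargements form an infinite connected set of sites that are not neutral for $\gamma'$. These sites lie in $\mathcal G$, so they are plus.

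On $\mathcal P$, consider a self-avoiding path realizing this event, up to its first exit from $B_{L/2}$. It cannot visit a block of $\mathcal G'$, since that block would satisfy (b). So a block near the origin lies in a component of the complement of $\mathcal G'$ of diameter at least $cL/M$. Lemma~\ref{peierls} gives $\PP(\mathcal P)\le Ce^{-cL/M}$. By \eqref{perc},
\[
\pi_{B_L}(g_0)-\nu(g_0)\le Cne^{-cL/\log n}\le e^{-\sqrt L}\qquad(L\ge n).
\]
Since $\mu^+$ dominates $\nu$, this proves (ii). The same argument around any point $x$, with $L\to\infty$, gives $\mu^+(g_x)=\nu(g_x)$. A monotone coupling of $\nu$ and $\mu^+$ therefore has no discrepancies, so $\mu^+=\nu$. Now (i) follows from \eqref{nuplus}.
\end{proof}

\section{Phase ordering}\label{S6}

It remains to couple $\gamma_t$ with $\xi_t$ well enough to apply Theorem~\ref{stable}.

\begin{lemma}\label{contract}
For every $p\ge1$ there is a $C$ such that, if $n$ is large and $b\ge C\sqrt{(\log n)/n}$, then $\Delta(t)\le n^{-p}$ for $C\log n\le t\le n^p$.
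\end{lemma}

\begin{proof}
By \eqref{roots} we can fix $\zeta>0$ with $\kappa:=e^\zeta\sqrt{x_1x_3}<1$. Put $t_1=C_3\log n$ with $C_3$ large. By Propositions~\ref{kinreg} and~\ref{static}(i), for every $x$ and $t_1\le s\le n^p$, both $u_{\gamma_s}(x)$ and $u_{\xi_s}(x)$ are within $\zeta$ of $r_*$ with probability at least $1-2n^{-p-2}$.

Let $h^\pm_t(x)\le Cn$ be the intensity of the discrepancies of type $\pm$ between $\gamma_t$ and $\xi_t$. A new discrepancy is a proposal accepted by exactly one of the two processes. Hence
\[
h^\pm_t(x)=e^{-(t-t_1)}h^\pm_{t_1}(x)+n\int_{t_1}^te^{-(t-s)}\,\EE\bigl|F(u^\mp_{\gamma_s}(x))-F(u^\mp_{\xi_s}(x))\bigr|\,ds.
\]
Moreover, $n\,\EE|u^\pm_{\gamma_s}(x)-u^\pm_{\xi_s}(x)|\le\phi*h^\pm_s(x)$. Within distance $\zeta$ of $x_1$ we have $|F'|\le e^\zeta x_3$, and within distance $\zeta$ of $x_3$ we have $|F'|\le e^\zeta x_1$. Therefore
\[
H(t)=\max\bigl\{x_3^{-1/2}\|h^+_t\|_\infty,\ x_1^{-1/2}\|h^-_t\|_\infty\bigr\}
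\]
satisfies
\[
H(t)\le Cne^{-(t-t_1)}+\int_{t_1}^te^{-(t-s)}\bigl(\kappa H(s)+Cn^{-p-1}\bigr)\,ds.
\]
By Gronwall's inequality, $H(t)\le Cne^{-(1-\kappa)(t-t_1)}+Cn^{-p-1}$. Finally, $\Delta(t)\le CH(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition~\ref{static}(i) shows that $\mu^+\ne\mu^-$. Put $\lambda=\varrho n$. For large $n$, condition \eqref{hyp} holds by Proposition~\ref{static}(ii), and the initial intensities are at most $\lambda$.

Take $t_0=\lambda^2$ and $p=2K+1$. Lemma~\ref{contract} gives $\Delta(t_0)\le n^{-p}\le t_0^{-K}$. Theorem~\ref{stable} now yields the stated bound with $c=1/(3A^2)$. Since $\xi_t$ has law $\mu^+$, convergence in total variation on bounded sets follows.

A discrepancy can be born at $x$ only when there is a discrepancy in $B(x,1)$. So the expected total number of discrepancies born in a bounded set $\Lambda$ is at most
\[
2an|\Lambda|\int_0^\infty\Delta(s)\,ds<\infty.
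\]
Each of them, and each initial discrepancy, has a finite lifetime. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Put
\[
\chi(t)=\sup_x\max_\pm\EE\bigl|F(u^\pm_t(x))-F(\phi*\rho^\pm_t(x))\bigr|.
\]
By \eqref{duhamel}, \eqref{mart} and Gronwall's inequality, $\chi(t)\le Cn^{-1/2}e^{at}$. So $\chi\to0$ uniformly on bounded time intervals.

Let $\zeta>0$. Comparison with \eqref{forced} for $q=0$ and Lemma~\ref{ode} give a $T$ such that $|\phi*\rho_t-r_*|\le\zeta$ for $t\ge T$. After increasing $T$, independently of $n$, we also have
\[
\lim_{n\to\infty}\ \sup_{t\ge T}\ \sup_x\ \PP\bigl(|u_t(x)-r_*|>\zeta\bigr)=0.
\]
For $t\le n^{1/c}$ this is Proposition~\ref{kinreg}. For $t\ge n^{1/c}$ it follows from Theorem~\ref{main} and Proposition~\ref{static}(i). Thus $\limsup_n\sup_t\chi(t)\le2a\zeta$. Since $\zeta$ is arbitrary, $\sup_t\chi(t)\to0$.

By \eqref{duhamel} and \eqref{kinetic}, the expectation in \eqref{lln} is at most $Cn^{-1/2}+\|\theta^\pm\|_1\sup_t\chi(t)$. This proves \eqref{lln}. For the generating functionals, use $\log(1+\theta/n)=\theta/n+O(n^{-2})$. The products are bounded in $L^2$, uniformly in $t$ and $n$, because $\gamma^\pm_t$ is dominated by a Poisson process of intensity $\varrho n$.
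\end{proof}

\appendix
\section{Appendix}

The first fact is Bernstein's inequality for Poisson integrals. It follows from the usual exponential supermartingale.

\begin{lemma}\label{bernstein}
Let $M$ be the compensated integral of a predictable function $\psi$ with respect to a Poisson process of intensity measure $\sigma$. Suppose that $|\psi|\le B/n$ and $\int\psi^2\,d\sigma\le V/n$. Then $\EE M^2\le V/n$, and for all $\delta>0$,
\[
\PP(|M|>\delta)\le2\exp\Bigl(-\frac{n\delta^2}{2V+2B\delta/3}\Bigr).
\]
\end{lemma}

The second fact is the Peierls argument. Sites of $\Z^d$ are adjacent if their $\ell^\infty$-distance is $1$, and diameters refer to this distance.

\begin{lemma}\label{peierls}
Let $d\ge2$. There is a $C=C(d)$ with the following property. Suppose that a random set $\mathcal D\subset\Z^d$ satisfies $\PP(S\subset\mathcal D)\le p^{|S|}$ for all finite $S$, where $Cp\le\frac12$. Then almost surely $\Z^d\setminus\mathcal D$ has exactly one infinite component $\mathcal G$. For $k\ge1$, the probability that a given site lies in a component of $\Z^d\setminus\mathcal G$ of diameter at least $k-1$ is at most $2(Cp)^k$.
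\end{lemma}

\begin{proof}
At most $C^l$ connected sets of $l$ sites contain or surround a given site. So almost surely all components of $\mathcal D$ are finite, and only finitely many of them surround the origin. We use the fact that the outer boundary of a connected set, visible from a given site or from infinity, is connected \cite[Lemma~2]{Tim}.

If all components of $\Z^d\setminus\mathcal D$ were finite, this fact would give a connected subset of $\mathcal D$ around every box. So there is an infinite component $\mathcal G$. Let $\mathcal H$ be a component of $\Z^d\setminus\mathcal G$. The sites of $\mathcal H$ adjacent to $\mathcal G$ form a connected subset of $\mathcal D$, which is finite and separates $\mathcal H$ from $\mathcal G$. Hence $\mathcal H$ is finite, and $\mathcal G$ is unique. The same subset contains or surrounds every site of $\mathcal H$, and it has more than $\operatorname{diam}\mathcal H$ elements. Summing $(Cp)^l$ over $l\ge k$ gives the bound.
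\end{proof}

\begin{thebibliography}{99}\small

\bibitem{vdB} J.~van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, \emph{Comm. Math. Phys.} 152 (1993), 161--166.

\bibitem{CM} P.~Caputo and F.~Martinelli, Phase ordering after a deep quench: the stochastic Ising and hard core gas models on a tree, \emph{Probab. Theory Related Fields} 136 (2006), 37--80.

\bibitem{CCK} J.~T.~Chayes, L.~Chayes and R.~Koteck\'y, The analysis of the Widom--Rowlinson model by stochastic geometric methods, \emph{Comm. Math. Phys.} 172 (1995), 551--569.

\bibitem{CMR} L.~Chayes, J.~Machta and O.~Redner, Graphical representations for Ising systems in external fields, \emph{J. Stat. Phys.} 93 (1998), 17--32.

\bibitem{DMPV} A.~De Masi, I.~Merola, E.~Presutti and Y.~Vignaud, Coexistence of ordered and disordered phases in Potts models in the continuum, \emph{J. Stat. Phys.} 134 (2009), 243--306.

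\bibitem{DOPT} A.~De Masi, E.~Orlandi, E.~Presutti and L.~Triolo, Glauber evolution with Kac potentials.~I, \emph{Nonlinearity} 7 (1994), 633--696.

\bibitem{DH} D.~Dereudre and P.~Houdebert, Sharp phase transition for the continuum Widom--Rowlinson model, arXiv:1807.04988.

\bibitem{DS} P.~Diaconis and D.~Stroock, Geometric bounds for eigenvalues of Markov chains, \emph{Ann. Appl. Probab.} 1 (1991), 36--61.

\bibitem{FKKO} D.~Finkelshtein, Yu.~Kondratiev, O.~Kutoviy and M.~J.~Oliveira, Dynamical Widom--Rowlinson model and its mesoscopic limit, arXiv:1405.6187.

\bibitem{FSS} L.~R.~Fontes, R.~H.~Schonmann and V.~Sidoravicius, Stretched exponential fixation in stochastic Ising models at zero temperature, \emph{Comm. Math. Phys.} 228 (2002), 495--518.

\bibitem{GG} S.~Ganguly and R.~Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.

\bibitem{GK} N.~L.~Garcia and T.~G.~Kurtz, Spatial birth and death processes as solutions of stochastic equations, \emph{ALEA} 1 (2006), 281--303.

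\bibitem{GH} H.-O.~Georgii and O.~H\"aggstr\"om, Phase transition in continuum Potts models, \emph{Comm. Math. Phys.} 181 (1996), 507--528.

\bibitem{GSi} R.~Gheissari and A.~Sinclair, Low-temperature Ising dynamics with random initializations, arXiv:2106.11296.

\bibitem{GS} R.~Gheissari and A.~Sly, Rapid phase ordering of Ising dynamics on $\Z^2$, arXiv:2605.08052.

\bibitem{HLM} O.~H\"aggstr\"om, M.~N.~M.~van Lieshout and J.~M{\o}ller, Characterization results and Markov chain Monte Carlo algorithms including exact simulation for some spatial point processes, \emph{Bernoulli} 5 (1999), 641--658.

\bibitem{LL} J.~L.~Lebowitz and E.~H.~Lieb, Phase transition in a continuum classical system with finite interactions, \emph{Phys. Lett. A} 39 (1972), 98--100.

\bibitem{LMP} J.~L.~Lebowitz, A.~Mazel and E.~Presutti, Liquid--vapor phase transitions for systems with finite-range interactions, \emph{J. Stat. Phys.} 94 (1999), 955--1025.

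\bibitem{Lig} T.~M.~Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{Pre} E.~Presutti, \emph{Scaling Limits in Statistical Mechanics and Microstructures in Continuum Mechanics}, Springer, 2009.

\bibitem{Rue} D.~Ruelle, Existence of a phase transition in a continuous classical system, \emph{Phys. Rev. Lett.} 27 (1971), 1040--1041.

\bibitem{She} S.~Sheffield, \emph{Random Surfaces}, Ast\'erisque 304, 2005.

\bibitem{Tim} \'A.~Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc. Amer. Math. Soc.} 141 (2013), 475--480.

\bibitem{WR} B.~Widom and J.~S.~Rowlinson, New model for the study of liquid--vapor phase transitions, \emph{J. Chem. Phys.} 52 (1970), 1670--1684.

\end{thebibliography}

\end{document}
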